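\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\IRV}{\mathcal{IRV}}

\begin{document}
\title{\bf\Large Stability and flow sojourn time in fair\\ bandwidth-sharing networks with heavy tails}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a network in which randomly arriving flows share bandwidth under a weighted $\alpha$-fair or max-min fair rule. The topology is arbitrary, the inputs are renewal, and the flow sizes need only have finite means. We prove that the network is stable exactly when its load is strictly below capacity. This confirms the stability conjecture for general size distributions. We also show that the stationary number of flows has all moments. For a route with intermediate regularly varying sizes, we obtain the exact tail asymptotics of the sojourn time of a flow and of the stationary workload, however heavy the tails on the other routes are. The constants are explicit when the route uses one link. The proofs rest on a bound for the population size and on a principle of a single big jump that follows from it.
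\end{abstract}

\section{Introduction}

What a user of a data network observes is the time $U$ needed to transfer a file. In the flow-level model of Massouli\'e and Roberts \cite{MR}, transfers, called flows, arrive at random on fixed routes. The flows present share the link capacities, usually according to one of the $\alpha$-fair rules of Mo and Walrand \cite{MW}. This family includes proportional fairness ($\alpha=1$) and max-min fairness ($\alpha=\infty$). The basic questions are whether a steady state exists and how $\P(U>x)$ decays as $x\to\infty$. The first is expected to be decided by the following condition alone.
\begin{itemize}
\item[(1a)] The load offered to each link is smaller than its capacity.
\end{itemize}

For Poisson arrivals and exponential sizes, (1a) implies stability \cite{VLK,BM}. File sizes, however, are commonly modelled by Pareto-type distributions. The \emph{stability conjecture}, discussed in \cite{PTFA}, is that (1a) suffices for general size distributions.

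Massouli\'e \cite{Ma} proved it for proportional fairness and phase-type sizes. Gromoll and Williams \cite{GW} derived a fluid model for general sizes. Paganini, Tang, Ferragut and Andrew \cite{PTFA} proved that the fluid model is stable for all $\alpha\in(0,\infty)$, and Fu and Williams \cite{FW} extended their analysis. The passage from the fluid model back to the random network, due to Lee \cite{Lee}, requires a light-tail restriction. For $\alpha=\infty$, Bramson \cite{Br} proved stability when the sizes have a moment of order greater than two. To our knowledge, the conjecture has remained open on general networks for Pareto sizes when $\alpha<\infty$, and for sizes with infinite variance when $\alpha=\infty$.

The second question is well understood for one link. In the $M/GI/1$ processor-sharing queue with load $\rho$ and regularly varying size $\sigma$, Zwart and Boxma \cite{ZB} showed that $\P(U>x)\sim\P(\sigma>(1-\rho)x)$. See \cite{NQ,GRZ} for other proofs and extensions, and \cite{BOZ} for discriminatory sharing. The survey \cite{BNZ} relates this equivalence to geometric bounds on the queue length and extends it to certain networks. We know of no such result for $\alpha$-fair sharing on a general network throughout the region (1a). Besides the missing stability theorem, there is the difficulty that the model is not monotone: an extra flow on one route may slow down a second route and thereby speed up a third.

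We answer both questions for every topology and every $\alpha\in(0,\infty]$. The inputs are independent renewal processes satisfying the usual irreducibility assumptions, and only first moments are required. If the size $\sigma$ of a tagged flow on route $r$ has an intermediate regularly varying distribution, then
\[
\P(U>x)\sim\P(\sigma>\gamma_r x),
\]
where $\gamma_r$ is the long-run throughput of a flow that stays on route $r$ forever. This holds whether the tagged flow finds the network empty or in steady state.

The form of our tail results comes from Foss and Miyazawa \cite{FM}, who treated another non-monotone characteristic, the sojourn time in a feedback queue. They bound it by a quantity with a tail of the same order, deduce a \emph{principle of a single big jump} (PSBJ) as an equivalence of events, and find the constant from the law of large numbers for the system after the jump. Their bound is the busy period. That is too large here, because a big flow on any route prolongs it. We use instead the size of the tagged flow multiplied by the time-averaged number of flows. The main task is to show that this average has all moments, uniformly in time, when the sizes have only one. We do so by treating the big flows separately from the others, and the same estimate yields stability.

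Three further ingredients are borrowed. For the flows of moderate size we use the fluid Lyapunov function of \cite{PTFA}, cut off at a finite level. The correction of a test function by residual inter-arrival times is a standard device, used for example in \cite{Br}. The description of $U$ through a permanent flow, and the passage from estimates on its service to tail asymptotics, follow \cite{NQ,GRZ}.

Section \ref{sec:main} contains the model and the main results. The population bound and the PSBJ are stated in Section \ref{sec:psbj}, and the proofs are in Section \ref{sec:proofs}. Appendix \ref{app:facts} collects standard facts, and Appendix \ref{app:small} proves a minorisation lemma.

We write $\ol G=1-G$, $1(\cdot)$ for an indicator, and $|n|$ for the sum of the coordinates of a nonnegative vector $n$. The relation $f(x)\sim g(x)$ means $f(x)/g(x)\to1$ as $x\to\infty$. As in \cite{FM}, events satisfy $E_x\simeq F_x$ if $\P(E_x\triangle F_x)=o(\P(F_x))$.

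\medskip
\noindent{\it Classes of heavy-tailed distributions.} Let $\ol G(x)>0$ for all $x$.
\begin{enumerate}
\item $G$ is \emph{regularly varying} with index $-a$ if $\ol G(cx)\sim c^{-a}\ol G(x)$ for all $c>0$.
\item $G$ is \emph{intermediate regularly varying}, $G\in\IRV$, if
\[
\lim_{c\downarrow1}\liminf_{x\to\infty}\ol G(cx)/\ol G(x)=1 .
\]
\end{enumerate}
The second class contains the first; see \cite{FKZ}.

\section{The network model and main results}\label{sec:main}

We first describe the network, then introduce the tagged and the permanent flow, and then state the results.

\subsection{Bandwidth-sharing network}

There are $R$ routes. The feasible bandwidth vectors form a compact convex set $\cC\subset\mathbb R_+^R$. This set contains a strictly positive vector, and $0\le\Lambda'\le\Lambda\in\cC$ implies $\Lambda'\in\cC$. In the main example each route is a nonempty set of links, link $l$ has capacity $B_l>0$, and
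\begin{equation}\label{links}
\cC=\Big\{\Lambda\ge0:\ \sum_{r:\,l\in r}\Lambda_r\le B_l\ \text{ for all }l\Big\}.
\end{equation}
Let $\bar c$ be the largest coordinate of any point of $\cC$.

Fix weights $w_r>0$ and $\alpha\in(0,\infty]$. When route $r$ carries $n_r$ flows, $r=1,\dots,R$, the bandwidths $\Lambda(n)\in\cC$ are chosen as follows. If $n_r=0$ then $\Lambda_r(n)=0$. For $\alpha<\infty$, the other coordinates maximise
\begin{equation}\label{fair}
\sum_{r:\,n_r>0}w_rn_r\,\psi(\Lambda_r/n_r),\qquad
\psi(u)=\begin{cases}u^{1-\alpha}/(1-\alpha),&\alpha\ne1,\\ \log u,&\alpha=1.\end{cases}
\end{equation}
For $\alpha=\infty$, they maximise the smallest of the numbers $\Lambda_r/(w_rn_r)$, then the second smallest, and so on. Each flow on route $r$ is served at rate
\[
\phi_r(n)=\Lambda_r(n)/n_r\in(0,\bar c\,],
\]
and leaves when the service it has received equals its size. We set $\phi_r(n)=0$ if $n_r=0$.

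We use the following assumptions.
\begin{itemize}
\item[(i)] On route $r$, the inter-arrival times are i.i.d.\ copies of a positive variable $\tau_r$ with finite mean $1/\lambda_r$. The sizes are i.i.d.\ and positive, with distribution $G_r$ and finite mean $b_r$. The $2R$ sequences are independent.
\item[(ii)] The distribution of each $\tau_r$ has unbounded support and is spread out, that is, some convolution power has a nonzero absolutely continuous component.
\item[(iii)] With $\rho_r=\lambda_rb_r$, we have $(1+\delta)\rho\in\cC$ for some $\delta>0$.
\end{itemize}
Poisson arrivals satisfy (ii), which is used only to obtain irreducibility and convergence to equilibrium. In the case \eqref{links}, condition (iii) is (1a).

A state $z$ consists of the remaining sizes of the flows on each route and the times $v_r$ until the next arrivals. Let $n_r(y)$ be the number of flows on route $r$ with remaining size greater than $y$. We write
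\[
n(y)=(n_1(y),\dots,n_R(y)),\qquad n=n(0),
\]
and $\bn$ for the whole function $y\mapsto n(y)$. The state $Z(t)$ is a right-continuous Markov process. Let $N(t)$ be its vector of flow counts, $W_r(t)$ the total remaining size on route $r$, and $A(s,t]$ the number of arrivals in $(s,t]$. For each $h>0$, every moment of $A(s,s+h]$ is bounded uniformly in $s$ and in the initial state.

We call the network \emph{stable} if $Z$ has a unique stationary distribution $\pi$ and, from every initial state, $Z$ hits each set of positive $\pi$-measure a.s.\ and the law of $Z(t)$ converges to $\pi$ in total variation. In particular, $Z$ is then positive Harris recurrent.

\subsection{Tagged flow and permanent flow}

A tagged flow of size $\sigma$, with distribution $G_r$, arrives on route $r$ at time $0$. Its size is independent of the state of the rest of the network and of the later input. We consider two scenarios.
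\begin{itemize}
\item[(2a)] The tagged flow finds the network empty.
\item[(2b)] The tagged flow is a typical arrival on route $r$ in the stationary network. That is, the rest of the state has the Palm distribution $\lambda_r^{-1}\E_\pi\sum_i1(Z_i\in\cdot)$. The sum is over the arrivals on route $r$ in $(0,1]$, and $Z_i$ is the state just after the $i$th of them with that flow removed.
\end{itemize}
Let $U$ be the sojourn time of the tagged flow.

A \emph{permanent flow} is a flow of infinite size. It is counted in $N$ and in every $n_r(y)$. Replace the tagged flow by a permanent one, and let
\[
S(t)=\int_0^t\phi_r(N(s))\,ds
\]
be the service that it receives by time $t$. The two networks coincide until the tagged flow leaves. Hence
\begin{equation}\label{US}
\{U>x\}=\{\sigma>S(x)\},\qquad\text{and $S$ is independent of $\sigma$.}
\end{equation}

\subsection{Main results}

All results hold for every $\alpha\in(0,\infty]$ and all weights. They are proved in Section \ref{sec:proofs}.

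\begin{theorem}\label{thm:stab}
Assume {\rm(i)} and {\rm(ii)}. The network has a stationary distribution if and only if {\rm(iii)} holds. In that case it is stable, and
\[
\E_\pi|N|^p<\infty\qquad\text{for all }p>0 .
\]
Under {\rm(iii)}, the network with one permanent flow on any given route $r$ is also stable, and $|N|$ has all moments under its stationary distribution $\pi^{(r)}$.
\end{theorem}

\begin{remark}\rm
The moments of $|N|$ are finite even when the mean workload is infinite. For Poisson arrivals and exponential sizes, exponential tail bounds are known \cite{STZ}. We do not claim exponential moments for general sizes.
\end{remark}

The throughput of the permanent flow is
\begin{equation}\label{gamma}
\gamma_r=\E_{\pi^{(r)}}\phi_r(N)\in(0,\bar c\,].
\end{equation}

\begin{theorem}\label{thm:U}
Assume {\rm(i)--(iii)}, and let $G_r\in\IRV$ for the route $r$ of the tagged flow. Then, in both scenarios {\rm(2a)} and {\rm(2b)},
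\[
\P(U>x)\sim\ol G_r(\gamma_rx).
\]
\end{theorem}

Nothing beyond a finite mean is assumed on the other routes. They affect the asymptotics only through $\gamma_r$.

\begin{corollary}\label{cor:explicit}
Assume {\rm(i)--(iii)}.

\noindent{\rm(a)} If $G_r$ is regularly varying with index $-a$, then $\P(U>x)\sim\gamma_r^{-a}\,\ol G_r(x)$.

\noindent{\rm(b)} If $\cC$ is given by \eqref{links}, then
\[
\gamma_r\le\min_{l\in r}\Big(B_l-\sum_{j:\,l\in j}\rho_j\Big).
\]
Equality holds if route $r$ consists of one link, whatever the rest of the network is.
\end{corollary}

The next statement needs no regularity of the tails.

\begin{corollary}\label{cor:moments}
Assume {\rm(i)--(iii)}. In both scenarios and for each $p>0$, there is $C<\infty$ such that
\[
(\sigma/\bar c)^p\le\E(U^p\mid\sigma)\le C\sigma^p .
\]
In particular, $\E U^p<\infty$ if and only if $\E\sigma^p<\infty$.
\end{corollary}

Our last result concerns the stationary workload, whose tail is heavier than that of $U$.

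\begin{theorem}\label{thm:W}
Assume {\rm(i)--(iii)} and $G_r\in\IRV$. Then
\[
\P_\pi(W_r>x)\sim\frac{\lambda_r}{\gamma_r}\int_x^\infty\ol G_r(y)\,dy .
\]
Moreover, under $\pi$,
\[
\{W_r>x\}\simeq\{\text{some flow on route $r$ has remaining size greater than }x\}.
\]
\end{theorem}

\begin{remark}\rm
For one route and one link of unit capacity, $\gamma_1=1-\rho_1$. Theorem \ref{thm:U} then agrees with \cite{ZB}, and Theorem \ref{thm:W} agrees with the classical workload asymptotics for the $GI/GI/1$ queue (see \cite{FKZ}). For a route with several links we have no closed formula for $\gamma_r$ in general.
\end{remark}

\section{Population size and the principle of a single big jump}\label{sec:psbj}

The following estimate underlies all the main results.

\begin{theorem}\label{thm:pop}
Assume {\rm(i)} and {\rm(iii)}. For every sufficiently large $\beta$ there is $C<\infty$ such that
\begin{equation}\label{pop}
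\E_z\int_0^t|N(s)|^\beta\,ds\le C\Big(1+t+\int_0^{\bar c(t+1)}|n(y)|^{\beta+1}\,dy\Big)
\end{equation}
for all $t\ge0$ and all initial states $z$, including states with permanent flows.
\end{theorem}

However big an initial flow is, it enters the right-hand side only through the part of it that could be served by time $t+1$. So a big flow raises the bound on the time-averaged population by a bounded amount. This gives the following control of the service of the tagged flow.

\begin{corollary}\label{cor:S}
Assume {\rm(i)--(iii)}, and replace the tagged flow in {\rm(2a)} or {\rm(2b)} by a permanent one. Then $S(t)/t\to\gamma_r$ a.s.\ and, for every $\beta>0$,
\begin{equation}\label{env}
\sup_{t>0}\ \frac1t\,\E\int_0^t|N(s)|^\beta\,ds<\infty,\qquad
\sup_{t>0}\ \E\Big(\frac t{S(t)}\Big)^\beta<\infty .
\end{equation}
\end{corollary}

The PSBJ says that a long sojourn is caused by one big size, namely that of the tagged flow itself.

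\begin{theorem}\label{thm:psbj}
Under the assumptions of Theorem \ref{thm:U}, in both scenarios,
\[
\{U>x\}\simeq\{\sigma>\gamma_rx\}.
\]
\end{theorem}

\section{Proofs of the theorems}\label{sec:proofs}

The letters $c$ and $C$ denote positive finite constants that do not depend on the state or on time. They may change from line to line.

\subsection{Proof of Theorem \ref{thm:pop}}

By (iii), we can fix $\eps>0$ with $(1+\eps)^3\rho\in\cC$. Put $\hat\rho=(1+\eps)^2\rho$. For $n\ne0$, let $\phi_*=\min\{\phi_r(n):n_r>0\}$. The next lemma contains all that this proof uses about fairness. For $\alpha<\infty$, the argument for \eqref{F} is that of \cite{PTFA}.

\begin{lemma}\label{lem:fair}
There are positive constants $q,h_1,\dots,h_R,c,c_0$ such that, for all $n\ne0$,
\begin{gather}
\sum_{r:\,n_r>0}h_r\,\phi_r^{-q}\big(\hat\rho_r^{\,q+1}-\Lambda_r^{q+1}\big)\le-c\,\phi_*^{-q},\label{F}\\
c_0/|n|\le\phi_*\le R\bar c/|n|.\label{rate}
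\end{gather}
\end{lemma}

\begin{proof}
All sums are over the routes with $n_r>0$.

Let $\alpha<\infty$. Take $q=\alpha$ and $h_r=w_r\hat\rho_r^{-\alpha}$. At the maximiser, the derivative of \eqref{fair} in the direction of the point $(1+\eps)\hat\rho\in\cC$ is nonpositive:
\[
\sum_r w_r\phi_r^{-\alpha}\big((1+\eps)\hat\rho_r-\Lambda_r\big)\le0 .
\]
By convexity, $\hat\rho_r^{\,\alpha+1}-\Lambda_r^{\alpha+1}\le(\alpha+1)\hat\rho_r^{\,\alpha}(\hat\rho_r-\Lambda_r)$. So the left side of \eqref{F} is at most $-(\alpha+1)\eps\sum_rw_r\hat\rho_r\phi_r^{-\alpha}$, and \eqref{F} follows.

Let $\alpha=\infty$. Put $u_r=\phi_r/w_r$ and $u_*=\min_ru_r$. Some route $j$ with $u_j=u_*$ satisfies $\Lambda_j\ge(1+\eps)\hat\rho_j$, since otherwise a small move from $\Lambda$ towards $(1+\eps)\hat\rho$ would increase $u_*$. Choose $q$ with $(1+\eps)^{q+1}\ge R+1$, and take $h_r=w_r^q\hat\rho_r^{-q-1}$. The left side of \eqref{F} equals
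\[
\sum_ru_r^{-q}\big(1-(\Lambda_r/\hat\rho_r)^{q+1}\big)\le u_*^{-q}\big(R-(1+\eps)^{q+1}\big)\le-u_*^{-q}.
\]
Since $u_*\le\phi_*/\min_rw_r$, we again obtain \eqref{F}.

In both cases, \eqref{F} gives
\[
c\,\phi_*^{-q}\le\sum_rh_r\phi_r^{-q}\Lambda_r^{q+1}=\sum_rh_rn_r^q\Lambda_r\le C|n|^q .
\]
This is the lower bound in \eqref{rate}. For the upper bound, consider a route with $n_r\ge|n|/R$.
\end{proof}

Until the last step, all remaining sizes are finite.

\medskip
\noindent{\bf Step 1: the test function.}
Fix $\beta\ge2q+1$ and let $k=(\beta+1)/(q+1)\ge2$. Put
\[
\nu_r=(1+\eps)\lambda_r,\qquad\theta=(1+\eps)^{-(q+1)/q},\qquad
p_r(y)=\Big(1-\frac\theta{b_r}\int_0^y\ol G_r(u)\,du\Big)^{-q}.
\]
The function $p_r$ is the weight from \cite{PTFA}. It is Lipschitz and satisfies
\begin{equation}\label{p}
1=p_r(0)\le p_r\le(1-\theta)^{-q},\qquad p_r'=q\theta b_r^{-1}\,\ol G_r\,p_r^{1+1/q}\quad\text{a.e.}
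\end{equation}

Let $M,\kappa,\kappa'>0$ be parameters to be chosen. For a vector $f=(f_1,\dots,f_R)$ of bounded nonnegative functions on $[0,\infty)$, define
\begin{align*}
L(f)&=\frac1M\sum_rh_r\int_0^Mf_r^{q+1}p_r\,dy,\qquad H_a(f)=\sum_r\int_a^\infty f_r^{\beta+1}\,dy,\\
\Psi(f)&=M\,L(f)^k+\kappa H_M(f)+\kappa'H_0(f),\\
D_r(f)&=k(q+1)L(f)^{k-1}h_r\int_0^Mf_r^qp_r\ol G_r\,dy\\
&\qquad+(\beta+1)\Big(\kappa\int_M^\infty f_r^\beta\ol G_r\,dy+\kappa'\int_0^\infty f_r^\beta\ol G_r\,dy\Big).
\end{align*}
The function $\Psi$ is linear in a very big size. This is why one moment will suffice.

Let $\bn+1$ denote the vector of functions $n_j(\cdot)+1$, $j=1,\dots,R$. An arrival of size $\sigma$ on route $r$ turns $\bn$ into $\bn'$ by adding $1(y<\sigma)$ to $n_r(y)$. Differentiate $\Psi$ along the segment from $\bn$ to $\bn'$, bound each function on this segment by $\bn+1$, and average over $\sigma$. We get
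\begin{equation}\label{jump}
0\le\E\big[\Psi(\bn')-\Psi(\bn)\big]\le D_r(\bn+1)\le C(1+|n|)^\beta .
\end{equation}

Between arrivals, $n_r(\cdot)$ is shifted to the left at speed $\phi_r$. The quantities $L(\bn)$, $H_a(\bn)$ and $D_r(\bn+1)$ are then absolutely continuous in time, also across departures. A dot denotes the time derivative, which exists a.e. We have
\begin{align*}
M\dot L&=\sum_rh_r\phi_r\Big(n_r(M)^{q+1}p_r(M)-n_r^{q+1}-\int_0^Mn_r(y)^{q+1}p_r'(y)\,dy\Big),\\
\dot H_a&=-\sum_r\phi_r\,n_r(a)^{\beta+1}.
\end{align*}
In Steps 2--4 we choose $M,\kappa,\kappa'$ so that
\begin{equation}\label{drift}
\dot\Psi+\sum_r\nu_rD_r(\bn)\le-c|n|^\beta .
\end{equation}
Both sides vanish for $n=0$, so let $n\neq0$. The left side equals $kL^{k-1}\Delta+\kappa\Gamma_M+\kappa'\Gamma_0$, where
\begin{align*}
\Delta&=M\dot L+(q+1)\sum_r\nu_rh_r\int_0^Mn_r(y)^qp_r(y)\ol G_r(y)\,dy,\\
\Gamma_a&=-\sum_r\phi_rn_r(a)^{\beta+1}+(\beta+1)\sum_r\nu_r\int_a^\infty n_r(y)^\beta\ol G_r(y)\,dy .
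\end{align*}

\medskip
\noindent{\bf Step 2: flows of moderate size.}
For $a,u\ge0$ and $b>0$, maximisation over $u$ gives
\[
(q+1)au^q\le bu^{q+1}+q^qa^{q+1}b^{-q}.
\]
For a route with $n_r>0$, take $u=n_r(y)$, $a=\nu_rp_r\ol G_r$ and $b=\phi_rp_r'$. By \eqref{p},
\[
(q+1)\nu_rn_r(y)^qp_r\ol G_r\le\phi_rn_r(y)^{q+1}p_r'+\nu_r^{q+1}b_r^q\theta^{-q}\phi_r^{-q}\ol G_r\quad\text{a.e.}
\]
This is trivially true also where $\ol G_r=0$. The integral of the last term over $(0,M)$ is at most
\[
(\nu_rb_r)^{q+1}\theta^{-q}\phi_r^{-q}=\hat\rho_r^{\,q+1}\phi_r^{-q}.
\]
Since $\phi_rn_r^{q+1}=\phi_r^{-q}\Lambda_r^{q+1}$, Lemma \ref{lem:fair} yields
\begin{equation}\label{Delta}
\Delta\le-c_1|n|^q+C_1\sum_r\phi_rn_r(M)^{q+1},
\end{equation}
with $c_1$ and $C_1$ independent of $M$. The last sum is due to big flows crossing the level $M$.

\medskip
\noindent{\bf Step 3: big flows.}
Put $V=L(\bn)^{1/(q+1)}$, so that $L^{k-1}=V^{\beta-q}$. The function $n_r(\cdot)$ is nonincreasing, so $h_r\,y\,n_r(y)^{q+1}\le ML$ for $y\le M$. Hence there is $C_2$, independent of $M$, with
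\begin{equation}\label{V}
V\le C_2|n|,\qquad n_r(y)\le C_2(M/y)^{1/(q+1)}V\quad(0<y\le M).
\end{equation}
Choose $\zeta>0$ with $RC_1\bar c\,(\zeta C_2)^q\le c_1/2$. If $n_r(M)\le\zeta V$, then, as $\phi_rn_r(M)\le\Lambda_r\le\bar c$,
\[
C_1\phi_rn_r(M)^{q+1}\le C_1\bar c\,(\zeta C_2)^q|n|^q\le\frac{c_1}{2R}|n|^q .
\]
If $n_r(M)>\zeta V$, then $V^{\beta-q}\le\zeta^{q-\beta}n_r(M)^{\beta-q}$. Set
\[
\kappa=kC_1\zeta^{q-\beta},\qquad c_3=kc_1C_2^{-q}/2 .
\]
Then \eqref{Delta} and \eqref{V} give
\[
kL^{k-1}\Delta\le-c_3V^\beta+\kappa\sum_r\phi_rn_r(M)^{\beta+1}.
\]
The last sum cancels against the first term of $\kappa\Gamma_M$. In the second term of $\Gamma_M$ we use $n_r(y)\le n_r(M)\le C_2V$. This gives
\[
kL^{k-1}\Delta+\kappa\Gamma_M\le\Big(-c_3+\kappa(\beta+1)C_2^\beta\sum_r\nu_r\int_M^\infty\ol G_r(y)\,dy\Big)V^\beta .
\]
The constants $c_3,\kappa,C_2$ do not depend on $M$, and the means $b_r$ are finite. We can therefore fix $M$ so large that
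\begin{equation}\label{big}
kL^{k-1}\Delta+\kappa\Gamma_M\le-\tfrac12c_3V^\beta .
\end{equation}
From now on, constants may depend on $M$.

\medskip
\noindent{\bf Step 4: almost completed flows.}
The number $|n|$ can be much larger than $V$ if many flows are close to completion. The term $\Gamma_0$ deals with this. By \eqref{rate},
\[
\sum_r\phi_rn_r^{\beta+1}\ge c_0R^{-\beta-1}|n|^\beta .
\]
For $0<m\le M$,
\[
\int_0^\infty n_r(y)^\beta\ol G_r(y)\,dy\le m|n|^\beta+b_rn_r(m)^\beta .
\]
Fix $m$ so small that $(\beta+1)m\sum_r\nu_r\le c_0R^{-\beta-1}/2$, and bound $n_r(m)$ by \eqref{V}. We obtain
\[
\Gamma_0\le-c_4|n|^\beta+C_4V^\beta
\]
for some $c_4,C_4>0$. With $\kappa'=c_3/(2C_4)$, this and \eqref{big} prove \eqref{drift}.

\medskip
\noindent{\bf Step 5: terms of lower order.}
Let $\eta=\min(q,1)$. We claim that
\begin{gather}
D_r(\bn+1)-D_r(\bn)\le C(1+|n|)^{\beta-\eta},\qquad
\Big|\frac d{dt}D_r(\bn+1)\Big|\le C(1+|n|)^{\beta-\eta},\label{low}\\
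D_r(\bn+1)\le C\big(1+\Psi(\bn)\big)^{\beta/(\beta+1)}.\label{DPsi}
\end{gather}
The quantity $D_r(\bn+1)$ is built from integrals
\[
I=\int_0^\infty(n_j(y)+1)^eg(y)\,dy,\qquad e\in\{q,\,q+1,\,\beta\},
\]
where $g\ge0$ is bounded and integrable. Each satisfies $I\le C(1+|n|)^e$. Replacing $n_j(y)+1$ by $n_j(y)$ changes $I$ by at most $C(1+|n|)^{e-\eta}$. Shifting $n_j(\cdot)$ to the left by $u$ decreases $I$ by at most
\[
\|g\|_\infty\int_0^\infty\big((n_j(y)+1)^e-(n_j(y+u)+1)^e\big)\,dy\le\|g\|_\infty\,u\,(n_j+1)^e .
\]
Since $\phi_j(n_j+1)\le2\bar c$, it follows that $|\dot I|\le C(1+|n|)^{e-\eta}$. Now \eqref{low} follows from the product rule, because $k\ge2$ and $(k-1)(q+1)+q=\beta$.

Next, H\"older's inequality for the finite measure $g\,dy$ gives $I\le C(1+H_0(\bn))^{e/(\beta+1)}$. The same identity for the exponents, together with $\kappa'H_0\le\Psi$, gives \eqref{DPsi}.

\medskip
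\noindent{\bf Step 6: renewal arrivals.}
Choose $\tau^*$ with $\E\min(\tau_r,\tau^*)\ge1/\nu_r$ for all $r$. Define
\[
\chi_r(v)=\frac{\min(v,\tau^*)}{\E\min(\tau_r,\tau^*)},\qquad
\Phi(z)=\Psi(\bn)-\sum_r\chi_r(v_r)D_r(\bn+1).
\]
Then $\chi_r$ is bounded, $\chi_r(0)=0$, $0\le\chi_r'\le\nu_r$ and $\E\chi_r(\tau_r)=1$. By \eqref{DPsi},
\begin{equation}\label{Phi}
-C\le\Phi\le\Psi .
\end{equation}
Between arrivals, each $v_r$ decreases at unit speed. So \eqref{drift} and \eqref{low} give
\begin{equation}\label{Phidot}
\dot\Phi\le-c|n|^\beta+C(1+|n|)^{\beta-\eta}\le-\tfrac12c|n|^\beta+C' .
\end{equation}

Number the arrivals in the order of their epochs $T_1\le T_2\le\cdots$, handling simultaneous arrivals one at a time. Suppose that the $i$th arrival is on route $r$. It turns $\bn$ into $\bn'\ge\bn$, and it turns $v_r=0$ into a fresh copy $\tau_r'$ of $\tau_r$. Every $D_j$ is nondecreasing in its argument. Hence the jump of $\Phi$ is at most
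\[
J_i=\Psi(\bn')-\Psi(\bn)-\chi_r(\tau_r')D_r(\bn+1).
\]
Condition on everything that precedes the drawing of the new size and of $\tau_r'$; this includes $T_i$ and $r$. By \eqref{jump}, the conditional mean of $J_i$ is nonpositive, and that of $|J_i|$ is at most $C(1+|N(0)|+i)^\beta$. Since $A(0,t]$ has all moments, $\sum_iJ_i1(T_i\le t)$ is integrable and has nonpositive mean.

We add the jumps to the integral of \eqref{Phidot}, take expectations and use \eqref{Phi}. The result is
\[
\E_z\int_0^t|N(s)|^\beta\,ds\le C\big(1+t+\Psi(\bn)\big)\le C\Big(1+t+\int_0^\infty|n(y)|^{\beta+1}\,dy\Big).
\]
The second inequality uses Jensen's inequality for the term $ML^k$.

Finally, let $z$ be any initial state, possibly with permanent flows. Reduce every remaining size that exceeds $\bar c(t+1)$ to $\bar c(t+1)$. None of these flows can leave by time $t$, so $N$ is unchanged on $[0,t]$. The last bound, applied to the modified state, is \eqref{pop}. \qed

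\subsection{Proof of Theorem \ref{thm:stab}}\label{sec:stab}

We treat together the network without permanent flows and the network with one permanent flow on a given route. Let $Y$ be the largest finite remaining size, with $Y=0$ if there is none. Put
\[
\cK_K=\{z:\ |n|\le K,\ Y\le K,\ \max_rv_r\le K\}.
\]
The following lemma is proved in Appendix \ref{app:small}.

\begin{lemma}\label{lem:small}
Assume {\rm(i)} and {\rm(ii)}. For every $K$ and every integer $h\ge1$, there are a multiple $T$ of $h$, a number $\delta_0>0$ and a probability measure $\mu$ such that
\[
\P_z(Z(T)\in\cdot)\ge\delta_0\,\mu(\cdot)\qquad\text{for all }z\in\cK_K .
\]
The measure $\mu$ is concentrated on states with no flows of finite size.
\end{lemma}

\noindent{\bf Sufficiency.}
Assume (iii). For a fixed state, $|n(y)|\le1$ for all large $y$. So Theorem \ref{thm:pop} gives, for each large $\beta$,
\begin{equation}\label{avg}
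\limsup_{t\to\infty}\frac1t\int_0^t\E_z|N(s)|^\beta\,ds\le C_\beta,
\end{equation}
where $C_\beta$ does not depend on $z$. Fix $K_1$ with $C_\beta K_1^{-\beta}\le1/8$.

We next show that big flows are seldom present. Let $X(s)$ be the sum of $(y-K_2)^+$ over the finite remaining sizes $y$ at time $s$. It increases only at arrivals. By \eqref{rate}, it decreases at rate at least $c_0/K_1$ whenever $|N(s)|\le K_1$ and $Y(s)>K_2$. Since $X\ge0$, the elementary renewal theorem gives
\[
\limsup_{t\to\infty}\frac1t\int_0^t\P_z\big(|N(s)|\le K_1,\ Y(s)>K_2\big)\,ds\le\frac{K_1}{c_0}\sum_r\lambda_r\int_{K_2}^\infty\ol G_r(y)\,dy .
\]
Fix $K_2$ so that the right side is at most $1/8$. Then the events
\[
F_s=\{|N(s)|>K_1\text{ or }Y(s)>K_2\}
\]
satisfy $\limsup_{t\to\infty}t^{-1}\int_0^t\P_z(F_s)\,ds\le1/4$ for every $z$.

Fix an integer $h\ge1$. By (ii) and the renewal theorem, $v_r(t)$ converges in distribution to a proper law that does not depend on $z$. Hence there is $K_3$, independent of $z$, such that for all large $i$ the following holds with probability at least $3/4$: the interval $((i-1)h,ih]$ contains at most $K_3$ arrivals, all of size at most $K_3$, and $\max_rv_r(ih)\le K_3$. Put $K=K_1+K_2+K_3$. For such $i$ and every $s\in((i-1)h,ih]$,
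\[
\P_z(Z(ih)\in\cK_K)\ge3/4-\P_z(F_s).
\]
Averaging over $s$ and $i$ gives
\begin{equation}\label{occ}
\liminf_{m\to\infty}\frac1m\sum_{i=1}^m\P_z(Z(ih)\in\cK_K)\ge\frac12\qquad\text{for all }z .
\end{equation}

By \eqref{occ}, the chain $\{Z(ih)\}$ enters $\cK_K$ with probability at least $1/2$ from every state. By L\'evy's zero-one law it does so infinitely often a.s. Lemma \ref{lem:small}, \eqref{occ} and Theorem \ref{thm:MT} now show that this chain is positive Harris recurrent.

As this is true for every $h$, the chain $\{Z(i)\}$ is aperiodic. Let $\pi$ be its invariant distribution, and let $P^s$ be the transition kernel of $Z$. The measure $\pi P^s$ is also invariant for the chain, so $\pi P^s=\pi$. Thus $\pi$ is the unique stationary distribution of $Z$. The total variation distance between $P^t(z,\cdot)$ and $\pi$ is nonincreasing in $t$ and tends to zero along the integers. Hence the network is stable.

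Finally, \eqref{avg} gives $\E_\pi\min(|N|^\beta,K')\le C_\beta$ for every $K'$. Letting $K'\to\infty$ shows that all moments of $|N|$ are finite.

\medskip
\noindent{\bf Necessity.}
Let $\pi$ be any stationary distribution of the network without permanent flows. Some $\cK_K$ has positive measure, so $\pi_0:=\pi(N=0)>0$ by Lemma \ref{lem:small}.

The difference $W_r(t)-W_r(0)$ equals the work arriving on route $r$ in $(0,t]$ minus $\int_0^t\Lambda_r(N(s))\,ds$. Divide by $t$ and let $t\to\infty$. By stationarity the left side tends to zero in probability. The strong law of large numbers and the boundedness of $\Lambda_r$ then give
\begin{equation}\label{balance}
\E_\pi\Lambda(N)=\rho .
\end{equation}
Therefore $\pi_0<1$ and $\rho/(1-\pi_0)=\E_\pi(\Lambda(N)\mid N\ne0)\in\cC$. This is (iii). \qed

\subsection{Proofs of Theorems \ref{thm:psbj} and \ref{thm:U}, and of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:S}]
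Put $f(z)=\E_zS(1)$. The variables $S(i)-S(i-1)-f(Z(i-1))$ are bounded martingale differences, so their averages tend to zero a.s. The chain $\{Z(i)\}$ is positive Harris recurrent by Section \ref{sec:stab}. Hence, from every initial state,
\[
S(t)/t\to\int f\,d\pi^{(r)}=\gamma_r\quad\text{a.s.}
\]

The initial population has all moments. This is trivial in (2a). In (2b), the $p$th moment of the number of other flows is at most
\[
\lambda_r^{-1}\,\E_\pi\big[A(0,1]\,(|N(0)|+A(0,1])^p\big],
\]
which is finite by Theorem \ref{thm:stab}.

It is enough to prove \eqref{env} for large $\beta$. For $t\ge1$, the first bound follows from \eqref{pop}, because the integral there is at most $\bar c(t+1)|N(0)|^{\beta+1}$. For $t\le1$, it follows from $|N(s)|\le|N(0)|+A(0,1]$. By \eqref{rate} and Jensen's inequality,
\[
\frac t{S(t)}\le\Big(\frac1t\int_0^t\frac{c_0\,ds}{|N(s)|}\Big)^{-1}\le\frac1{c_0t}\int_0^t|N(s)|\,ds .
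\]
So the first bound in \eqref{env} implies the second.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:psbj} and \ref{thm:U}]
Let $Q(x)=\ol G_r(S(x))/\ol G_r(\gamma_rx)$. By \eqref{US},
\[
\P\big(\{U>x\}\triangle\{\sigma>\gamma_rx\}\big)=\ol G_r(\gamma_rx)\,\E|Q(x)-1| .
\]
Corollary \ref{cor:S} and \eqref{insens} give $Q(x)\to1$ a.s. By \eqref{potter},
\[
Q(x)\le K_G\max\big(1,\gamma_rx/S(x)\big)^d .
\]
Thus $\sup_x\E Q(x)^2<\infty$ by \eqref{env}, and so $\E|Q(x)-1|\to0$. This proves Theorem \ref{thm:psbj}. Theorem \ref{thm:U} follows on taking probabilities.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:explicit}]
Part (a) is immediate from Theorem \ref{thm:U}. For (b), apply the argument for \eqref{balance} to the flows of finite size in the network with a permanent flow on route $r$. It gives
\[
\E_{\pi^{(r)}}\Lambda_j(N)=\rho_j+\gamma_r1(j=r).
\]
Taking expectations in the constraint for a link $l\in r$ yields the inequality. If $l$ is the only link of route $r$, then $l$ is saturated at all times, since otherwise $\Lambda_r$ could be increased without changing the other coordinates. So equality holds.
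\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:moments}]
The lower bound holds because $\phi_r\le\bar c$. By \eqref{US}, \eqref{env} and Markov's inequality, $\P(U>x\mid\sigma)\le\min(1,C(\sigma/x)^\beta)$ for all $x>0$. Take $\beta>p$ and integrate against $px^{p-1}dx$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:W}}

Write $G=G_r$ and $\gamma=\gamma_r$. Extend the stationary network to the whole time axis. It is ergodic and is empty with positive probability, so every flow present at time $0$ arrived at a finite time.

Consider scenario (2b) with the tagged flow made permanent. Let $W'(s)$ be the total remaining size of the finite flows on route $r$. If we index the flows present at time $0$ by their arrival epochs $-s$, Campbell's formula gives, for measurable $F\ge0$,
\begin{equation}\label{campbell}
\E_\pi\sum_iF(y_i,W_r-y_i,|N|)=\lambda_r\int_0^\infty\E\big[F(\sigma-S(s),W'(s),|N(s)|)\,1(\sigma>S(s))\big]\,ds .
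\end{equation}
Here the $y_i$ are the remaining sizes on route $r$.

Let $E_x=\{\max_iy_i>x\}$, so that $E_x\subset\{W_r>x\}$. At most one flow satisfies both $y_i>x$ and $W_r-y_i\le x$, and if one does then $E_x$ occurs. On the other hand, if $W_r>x$, the largest flow satisfies
\[
y_i>\max\big(x-(W_r-y_i),\,x/|N|\big).
\]
Apply \eqref{campbell} to the indicators of these two conditions, and integrate out $\sigma$. We obtain
\begin{equation}\label{sandwich}
\int\E Q^-(x,s)\,m_x(ds)\le\frac{\P_\pi(E_x)}{\Theta(x)}\le\frac{\P_\pi(W_r>x)}{\Theta(x)}\le\int\E Q^+(x,s)\,m_x(ds),
\end{equation}
where
\begin{gather*}
\Theta(x)=\frac{\lambda_r}\gamma\int_x^\infty\ol G(y)\,dy,\qquad
m_x(ds)=\frac{\lambda_r\ol G(x+\gamma s)}{\Theta(x)}\,ds\quad(s>0),\\
Q^-=\frac{\ol G(S(s)+x)\,1(W'(s)\le x)}{\ol G(x+\gamma s)},\qquad
Q^+=\frac{\ol G\big(S(s)+\max(x-W'(s),\,x/|N(s)|)\big)}{\ol G(x+\gamma s)}.
\end{gather*}
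Note that $m_x$ is a probability measure. It remains to show that both ends of \eqref{sandwich} tend to $1$.

We have $S(s)/s\to\gamma$ by Corollary \ref{cor:S}, and $W'(s)$ converges in distribution by Theorem \ref{thm:stab}. So \eqref{insens} shows that $Q^\pm(x,s)\to1$ in probability as $\min(x,s)\to\infty$. By \eqref{integrated}, $m_x((0,s_0])\to0$ for each fixed $s_0$. Hence $Q^\pm\to1$ in probability under the measures $\P\otimes m_x$.

By \eqref{potter} and $|N(s)|\ge1$,
\[
Q^-\le Q^+\le K_G\max\big(|N(s)|,\,\gamma s/S(s)\big)^d .
\]
The density of $m_x$ is nonincreasing, so $m_x$ is a mixture of uniform distributions on intervals $(0,t)$. The two bounds in \eqref{env}, with $\beta\ge2d$, therefore give
\[
\sup_x\int\E\,Q^+(x,s)^2\,m_x(ds)<\infty .
\]
By uniform integrability, both ends of \eqref{sandwich} tend to $1$. Thus $\P_\pi(W_r>x)\sim\P_\pi(E_x)\sim\Theta(x)$. Since $E_x\subset\{W_r>x\}$, the two events are also equivalent. \qed

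\appendix
\section*{Appendix}

\section{Facts on heavy tails and on Harris chains}\label{app:facts}

Let $G\in\IRV$ be a distribution on $(0,\infty)$ with finite mean. The definition and the monotonicity of $\ol G$ give
\begin{equation}\label{insens}
\ol G(x')/\ol G(x)\to1\qquad\text{whenever }x\to\infty\text{ and }x'/x\to1 .
\end{equation}
The definition also provides $c>1$ with $K_G:=\sup_{x>0}\ol G(x/c)/\ol G(x)<\infty$. Iterating this bound, with $d=\log K_G/\log c$, we get
\begin{equation}\label{potter}
\ol G(ux)\le K_G\,u^{-d}\,\ol G(x),\qquad x>0,\quad0<u\le1 .
\end{equation}
By \eqref{insens}, $\int_x^{x+a}\ol G(y)\,dy\sim a\ol G(x)$ for every $a>0$. Hence
\begin{equation}\label{integrated}
\ol G(x)=o\Big(\int_x^\infty\ol G(y)\,dy\Big).
\end{equation}

The following results are in Chapters 9, 10, 13, 17 and 18 of \cite{MT}.

\begin{theorem}\label{thm:MT}
Consider a Markov chain with kernel $P$ on a standard Borel space. Let $\cK$ be a set such that $P^m(z,\cdot)\ge\delta_0\mu(\cdot)$ for all $z\in\cK$, for some $m\ge1$, $\delta_0>0$ and probability measure $\mu$.

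\noindent{\rm(a)} If $\cK$ is visited infinitely often a.s.\ from every state, then the chain is Harris recurrent. If also $\limsup_iP^i(z,\cK)>0$ for some $z\in\cK$, then it is positive Harris recurrent.

\noindent{\rm(b)} A positive Harris recurrent chain has a unique invariant distribution $\pi$. From every state it hits each set of positive $\pi$-measure a.s., and the time averages of any bounded measurable function converge a.s.\ to its $\pi$-mean. If the chain is aperiodic, then $P^i(z,\cdot)\to\pi$ in total variation for every $z$.
\end{theorem}

\section{Proof of Lemma \ref{lem:small}}\label{app:small}

The argument is a standard one: we force a long gap in the arrivals. Increase $K$ so that $G_r(K)>0$ for all $r$.

A spread-out distribution has a convolution power that dominates a positive multiple of Lebesgue measure on some interval (see \cite[Chapter VII]{As}). Further convolutions make this interval as long as we wish. So for each $r$ there are $m_r\ge1$ and $d_r\ge0$ such that the law of a sum of $m_r$ copies of $\tau_r$ dominates a positive multiple of Lebesgue measure on $[d_r,d_r+K+2]$. Put
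\[
T'=\max_rd_r+2K+2,\qquad K'=K+\sum_r(m_r+1),
\]
and let $\phi_{\min}>0$ be the smallest rate $\phi_r(n)$ over $|n|\le K'$ and $n_r>0$. Let $T$ be a multiple of $h$ greater than $T'+K/\phi_{\min}$. By (ii), there are $u_r>T$ with $\P(\tau_r\in[u_r,u_r+1])>0$.

Start from $z\in\cK_K$. Let $E$ be the event that, on every route $r$,
\begin{itemize}
\item the first $m_r+1$ arriving flows have sizes at most $K$;
\item the $m_r$ inter-arrival times between them have their sum in $[d_r,d_r+K+2]$;
\item the next inter-arrival time lies in $[u_r,u_r+1]$.
\end{itemize}
On $E$, these flows arrive by time $T'$, and no other flow arrives by time $T$. Hence $|N|\le K'$ on $[0,T]$, and all flows of finite size have left by time $T$.

The epoch of arrival number $m_r+2$ on route $r$ is $v_r+s+u$, where $s$ is the above sum and $u$ is the long inter-arrival time. Let
\[
I_r=[d_r+K+u_r+1,\ d_r+K+u_r+2].
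\]
For all $a\in I_r$, $v_r\in[0,K]$ and $u\in[u_r,u_r+1]$, we have $a-v_r-u\in[d_r,d_r+K+2]$. The routes are independent. Therefore the joint law of these $R$ epochs, restricted to $E$, dominates a positive multiple of Lebesgue measure on $\prod_rI_r$, and the multiple does not depend on $z\in\cK_K$.

The lemma follows, with $\mu$ the law of the state that has no finite flows and has $v$ uniform on $\prod_r(I_r-T)$. \qed

\begin{thebibliography}{99}

\bibitem{As} \textsc{Asmussen, S.} (2003). \textit{Applied Probability and Queues}, 2nd edition. Springer.

\bibitem{BM} \textsc{Bonald, T.; Massouli\'e, L.} (2001). Impact of fairness on Internet performance. \textit{Proceedings of ACM SIGMETRICS}, 82--91.

\bibitem{BNZ} \textsc{Borst, S.; N\'u\~nez-Queija, R.; Zwart, B.} (2006). Sojourn time asymptotics in processor-sharing queues. \textit{Queueing Systems}, \textbf{53}, 31--51.

\bibitem{BOZ} \textsc{Borst, S.; van Ooteghem, D.; Zwart, B.} (2005). Tail asymptotics for discriminatory processor-sharing queues with heavy-tailed service requirements. \textit{Performance Evaluation}, \textbf{61}, 281--298.

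\bibitem{Br} \textsc{Bramson, M.} (2010). Network stability under max-min fair bandwidth sharing. \textit{Annals of Applied Probability}, \textbf{20}, 1126--1176.

\bibitem{VLK} \textsc{de Veciana, G.; Lee, T.-J.; Konstantopoulos, T.} (2001). Stability and performance analysis of networks supporting elastic services. \textit{IEEE/ACM Transactions on Networking}, \textbf{9}, 2--14.

\bibitem{FKZ} \textsc{Foss, S.; Korshunov, D.; Zachary, S.} (2013). \textit{An Introduction to Heavy-Tailed and Subexponential Distributions}, 2nd edition. Springer.

\bibitem{FM} \textsc{Foss, S.; Miyazawa, M.} (2018). Customer sojourn time in $GI/GI/1$ feedback queue in the presence of heavy tails. \textit{Journal of Statistical Physics}, \textbf{173}; arXiv:1710.10503.

\bibitem{FW} \textsc{Fu, Y.; Williams, R. J.} (2020). Stability of a subcritical fluid model for fair bandwidth sharing with general file size distributions. \textit{Stochastic Systems}, \textbf{10}, 251--273.

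\bibitem{GW} \textsc{Gromoll, H. C.; Williams, R. J.} (2009). Fluid limits for networks with bandwidth sharing and general document size distributions. \textit{Annals of Applied Probability}, \textbf{19}, 243--280.

\bibitem{GRZ} \textsc{Guillemin, F.; Robert, P.; Zwart, B.} (2004). Tail asymptotics for processor-sharing queues. \textit{Advances in Applied Probability}, \textbf{36}, 525--543.

\bibitem{Lee} \textsc{Lee, N. H.} (2008). A sufficient condition for stochastic stability of an Internet congestion control model in terms of fluid model stability. PhD thesis, University of California, San Diego.

\bibitem{Ma} \textsc{Massouli\'e, L.} (2007). Structural properties of proportional fairness: stability and insensitivity. \textit{Annals of Applied Probability}, \textbf{17}, 809--839.

\bibitem{MR} \textsc{Massouli\'e, L.; Roberts, J. W.} (2000). Bandwidth sharing and admission control for elastic traffic. \textit{Telecommunication Systems}, \textbf{15}, 185--201.

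\bibitem{MT} \textsc{Meyn, S.; Tweedie, R. L.} (2009). \textit{Markov Chains and Stochastic Stability}, 2nd edition. Cambridge University Press.

\bibitem{MW} \textsc{Mo, J.; Walrand, J.} (2000). Fair end-to-end window-based congestion control. \textit{IEEE/ACM Transactions on Networking}, \textbf{8}, 556--567.

\bibitem{NQ} \textsc{N\'u\~nez-Queija, R.} (2002). Queues with equally heavy sojourn time and service requirement distributions. \textit{Annals of Operations Research}, \textbf{113}, 101--117.

\bibitem{PTFA} \textsc{Paganini, F.; Tang, A.; Ferragut, A.; Andrew, L. L. H.} (2012). Network stability under alpha fair bandwidth allocation with general file size distribution. \textit{IEEE Transactions on Automatic Control}, \textbf{57}, 579--591.

\bibitem{STZ} \textsc{Shah, D.; Tsitsiklis, J. N.; Zhong, Y.} (2014). Qualitative properties of $\alpha$-fair policies in bandwidth-sharing networks. \textit{Annals of Applied Probability}, \textbf{24}, 76--113.

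\bibitem{ZB} \textsc{Zwart, A. P.; Boxma, O. J.} (2000). Sojourn time asymptotics in the $M/G/1$ processor sharing queue. \textit{Queueing Systems}, \textbf{35}, 141--166.

\end{thebibliography}
\end{document}
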